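\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem*{maintheorem}{Theorem}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\numberwithin{equation}{section}

\newcommand{\dbar}{\bar\partial}
\newcommand{\ve}{\varepsilon}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\supp}{\operatorname{supp}}

\begin{document}

\title[Gleason's problem]{A solution operator for Gleason's problem on weakly pseudoconvex domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Gleason's problem is solved, in $H^\infty(\Omega)$ and in $A(\Omega)$, on every smoothly bounded pseudoconvex domain $\Omega\subset\C^2$. No condition on the type of the boundary is imposed. It is also solved on every bounded pseudoconvex domain in $\C^n$ with real-analytic boundary. The solution operator is linear and is built from iterated integrals of derivatives of the data. Its coefficients come from a $\dbar$ problem on $\C^n\times\mathbb P^{n-1}$.
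\end{abstract}

\maketitle

\section*{Introduction}

Let $\Omega\subset\C^n$ be a bounded domain and $p\in\Omega$. Write $H^\infty(\Omega)$ for the bounded holomorphic functions on $\Omega$, and $A(\Omega)$ for those that extend continuously to $\overline\Omega$. Given $f$ in one of these algebras, Gleason's problem asks for $g_1,\dots,g_n$ in the same algebra with
\[
f(z)-f(p)=\sum_{j=1}^n(z_j-p_j)\,g_j(z).
\]
The question goes back to \cite{Gle64}. A positive answer means that the coordinate functions generate the maximal ideal at $p$.

Leibenzon solved the problem on the ball, by a method that applies to smoothly bounded convex domains; see \cite{Hen71}. Strongly pseudoconvex domains were treated in \cite{KN71,Lie70,Ovr71}. For weakly pseudoconvex domains in $\C^2$, the known results restrict the boundary. Beatrous \cite{Bea80} assumes that a complex line through $p$ meets the boundary only at strongly pseudoconvex points. Forn{\ae}ss and {\O}vrelid \cite{FO83} assume that the boundary is real-analytic, and Noell \cite{Noe85} that it has finite type. Reinhardt domains are handled in \cite{BF97,LW01}. The version for functions smooth up to the boundary is studied in \cite{Ort84}. Some boundary hypothesis is necessary, since there are non-smooth pseudoconvex counterexamples \cite{BF98}. To the author's knowledge, the problem has remained open both for general smoothly bounded pseudoconvex domains in $\C^2$ and for real-analytic ones in general dimension.

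The usual approach reduces the problem to a $\dbar$-equation and then applies a sup-norm estimate. In the generality wanted here, no such estimate is available. It fails on a smoothly bounded pseudoconvex domain in $\C^2$ \cite{Ber93} and, in higher dimensions, on domains of finite type \cite{Du26}; for real-analytic domains in $\C^3$ see \cite{GSS19}. Nevertheless the following holds.

\begin{maintheorem}
Let $\Omega\subset\C^n$ be a bounded pseudoconvex domain with $C^\infty$ boundary. Assume that either
\begin{enumerate}
\item $n=2$, or
\item $\Omega$ has finite ideal type in the sense of Kohn, as is the case if $b\Omega$ is real-analytic.
\end{enumerate}
For each $p\in\Omega$ there are $\psi_j\in C^1(\overline\Omega)$ and bounded linear operators $K_j:H^\infty(\Omega)\to C^{1/2}(\overline\Omega)$ such that, for all $f\in H^\infty(\Omega)$, the functions $g_j=\psi_jf+K_jf$ are holomorphic and $f-f(p)=\sum(z_j-p_j)g_j$.
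\end{maintheorem}

Here $C^{1/2}$ is the H\"older space. The form of $g_j$ shows that the same operators solve Gleason's problem in $H^\infty(\Omega)$ and in $A(\Omega)$. The theorem is proved in Section \ref{S:Gleason}.

The strategy loosely resembles that of Chen and McNeal \cite{CM20} on the Hartogs triangle. They move the $\dbar$ problem to a product space, and there replace the canonical solution by iterated one-variable integrals that act on \emph{derivatives} of the data. Both steps have analogues here, although their formula is not used. The product space is now $\C^n\times\mathbb P^{n-1}$, and $b\Omega$ is lifted to it by the complex Gauss map. A function that is almost holomorphic along the lift determines an iterated integral, in the normal direction, of derivatives of $f$. These derivatives cost nothing in sup-norm, because bounded holomorphic functions gain half a derivative in complex tangential directions. The operator is built in Sections \ref{S:symbols} and \ref{S:operator}. It extends Leibenzon's formula, and its calculus is a finite-order form of that of microdifferential operators \cite{SKK73}. Its error is so smooth that Kohn's Sobolev estimates \cite{Koh73} remove it.

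What remains is to find the almost holomorphic functions. This is done for $n=2$ in Section \ref{S:two}. The main point is Proposition \ref{P:boundary}: the tangential Cauchy-Riemann equation can always be solved modulo an arbitrary power of the Levi form. Domains of finite ideal type are treated in Section \ref{S:ideal}. Arbitrary smoothly bounded pseudoconvex domains in dimension $n\ge3$ are not covered; see Remark \ref{R:open}.

\section{Symbols on a product space}\label{S:symbols}

Throughout, $\Omega\subset\C^n$, $n\ge2$, is bounded and pseudoconvex, with $C^\infty$ boundary $M$ and defining function $\rho$. Put $\delta=-\rho$, and let $U$ be a thin neighborhood of $M$, shrunk when necessary. Sobolev spaces based on $L^2$ are denoted $W^s$.

\subsection{The lift of the boundary}

Write $v\cdot w=\sum v_jw_j$ and $\partial=(\partial/\partial z_1,\dots,\partial/\partial z_n)$. On $U$ set
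\[
\theta=(\rho_{z_1},\dots,\rho_{z_n}),\qquad \nu=\bar\theta/|\theta|^2,
\]
so that $\theta\cdot\nu=1$. Let
\[
X=\C^n\times\mathbb P^{n-1},\qquad \Sigma=\{(z,[\theta(z)]):z\in M\}\subset X.
\]
Functions on $X$ are written as functions of $(z,\xi)$, homogeneous of degree $0$ in $\xi$. If $\tau_1,\dots,\tau_{n-1}$ is a smooth local frame of $\{v:\theta(z)\cdot v=0\}$, put
\begin{equation}\label{E:eta}
\eta_i=\frac{\xi\cdot\tau_i(z)}{\xi\cdot\nu(z)}.
\end{equation}
Then $(z,\eta)$ are smooth coordinates on $X$ in which $\Sigma=\{\rho=0,\ \eta=0\}$. For fixed $z$, the $\eta_i$ are holomorphic affine coordinates on $\mathbb P^{n-1}$, and they transform linearly when the frame is changed.

\begin{definition}\label{D:flat}
A function or form defined near $\Sigma$ is $l$-flat if it is of class $C^l$ and all its derivatives of order less than $l$ vanish on $\Sigma$. A homogeneous polynomial $B(z,\xi)$ of degree $d$ in $\xi$ is $l$-flat if $B/(\xi\cdot\nu)^d$ is.
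\end{definition}

\begin{definition}\label{D:system}
Let $p\in\Omega$. A Gleason system of order $N$ at $p$ consists of $C^{N+1}$ functions $a_1,\dots,a_n$ on a neighborhood of $\Sigma$ in $X$ such that each $\dbar a_j$ is $N$-flat and
\[
\sum_{j=1}^n(z_j-p_j)\,a_j=1.
\]
\end{definition}

\subsection{Polynomial symbols}

Fix $k\ge1$. For $a$ of class $C^{2k+1}$ near $\Sigma$, form the holomorphic Taylor polynomial in the fiber,
\[
a^\sharp=\sum_{|\alpha|\le k}\frac{1}{\alpha!}\,\partial_\eta^\alpha a(z,0)\,\eta^\alpha,\qquad Q_a(z,\xi)=(\xi\cdot\nu)^k\,a^\sharp .
\]
This does not depend on the frame. The function $Q_a$ is a homogeneous polynomial of degree $k$ in $\xi$, with coefficients in $C^{k+1}(\overline U)$. The map $a\mapsto Q_a$ is linear over functions of $z$, and $Q_1=(\xi\cdot\nu)^k$.

\begin{lemma}\label{L:B}
If $\dbar a$ is $2k$-flat, then the polynomials
\[
B_j=(\xi\cdot\nu)\,\frac{\partial Q_a}{\partial\bar z_j}-k\Big(\xi\cdot\frac{\partial\nu}{\partial\bar z_j}\Big)Q_a,\qquad j=1,\dots,n,
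\]
of degree $k+1$ are $k$-flat.
\end{lemma}

\begin{proof}
In the coordinates $(z,\eta)$, consider a derivative of $a-a^\sharp$ of order at most $k$ at a point of $\Sigma$. If it contains no $\partial/\partial\bar\eta_i$, it vanishes by the definition of $a^\sharp$. Otherwise it vanishes because $\partial a/\partial\bar\eta_i$ is $2k$-flat and $\partial a^\sharp/\partial\bar\eta_i=0$. Hence $\dbar(a-a^\sharp)$ is $k$-flat, and so is $\dbar a^\sharp$. Finally, the $\bar z_j$-derivative of $a^\sharp$ at fixed $\xi$ is $B_j/(\xi\cdot\nu)^{k+1}$.
\end{proof}

\section{The integral operator and its estimates}\label{S:operator}

In this section $f\in H^\infty(\Omega)$, $z\in U\cap\Omega$, and $\delta=\delta(z)$. For a polynomial $B(z,\xi)$ write
\[
B[f](z,t)=\big(B(z,\partial)f\big)(z-t\nu(z)).
\]
The coefficients of $B$ are frozen at $z$, and the derivatives of $f$ are evaluated at $z-t\nu(z)$.

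\subsection{Cauchy estimates}

Let $\tau_i$ be an orthonormal frame as in \eqref{E:eta}. By Taylor's formula for $\rho$, there are $c,t_0>0$ such that for $0\le t\le t_0$ the polydisc
\begin{equation}\label{E: polydisc}
\Big\{z-t\nu+\zeta_0\nu+\sum\zeta_i\tau_i:\ |\zeta_0|<c(t+\delta),\ |\zeta_i|<c\sqrt{t+\delta}\,\Big\}
\end{equation}
lies in $\Omega$. This familiar fact gives the following estimate.

\begin{lemma}\label{L:Cauchy}
Let $B$ be $l$-flat of degree $d$, with coefficients in $C^l(\overline U)$. For $0\le j\le l$ and $0\le t\le t_0$,
\[
\big|\nabla_z^jB[f](z,t)\big|\le C\,(t+\delta)^{l/2-d-j}\,\|f\|_\infty .
\]
\end{lemma}

\begin{proof}
Locally $B=\sum_\alpha c_\alpha(z)\,(\xi\cdot\nu)^{d-|\alpha|}\prod(\xi\cdot\tau_i)^{\alpha_i}$, and flatness gives $c_\alpha=O(\delta^{l-|\alpha|})$ for $|\alpha|<l$. By Cauchy's estimate on the polydisc above, the derivative of $f$ that multiplies $c_\alpha$ is $O\big((t+\delta)^{|\alpha|/2-d}\|f\|_\infty\big)$. This proves the case $j=0$.

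A $z$-derivative falls either on the coefficients of $B$, lowering $l$ by one, or on $f$, raising $d$ by one. In both cases the exponent drops by at most one.
\end{proof}

\subsection{The operator}

Fix $\chi\in C^\infty(\R)$ with $\chi=1$ for $t\le t_0/2$ and $\chi=0$ for $t\ge t_0$. Fix an integer $m\ge1$, and put $k=2m+2$.

\begin{definition}\label{D:G}
For $a$ of class $C^{2k+1}$ near $\Sigma$, let
\[
G_af(z)=\frac1{(k-1)!}\int_0^{\infty}\chi(t)\,t^{k-1}\,Q_a[f](z,t)\,dt .
\]
\end{definition}

Apart from the cutoff, this is the $k$-fold iterated integral along the normal of a $k$-th order derivative of $f$. The map $a\mapsto G_a$ is linear over functions of $z$.

\begin{proposition}\label{P:G}
Suppose that $\dbar a$ is $2k$-flat. The following hold on $U\cap\Omega$, with constants independent of $f$.
\begin{enumerate}
\item The derivatives of $\dbar G_af$ of order at most $m$ are bounded by $C\|f\|_\infty$.
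\item $G_1f=f+Sf$, where each derivative of $Sf$, of order $\ge0$, is bounded by a multiple of $\|f\|_\infty$.
\item $G_af=a(z,\theta(z))f+R_af$, where
\[
|R_af|\le C\|f\|_\infty,\qquad |\nabla R_af|\le C\delta^{-1/2}\|f\|_\infty .
\]
\end{enumerate}
\end{proposition}

\begin{proof}
Since $f$ is holomorphic, $\frac{d}{dt}B[f]=-\big((\xi\cdot\nu)B\big)[f]$ for every $B$. Note also that $z-t\nu(z)$ stays in a compact subset of $\Omega$ when $t\in\supp\chi'$.

(1) Differentiating under the integral sign gives
\[
\frac{\partial G_af}{\partial\bar z_j}=\frac1{(k-1)!}\int_0^\infty\chi\,t^{k-1}\Big(\frac{\partial Q_a}{\partial\bar z_j}-t\Big(\xi\cdot\frac{\partial\nu}{\partial\bar z_j}\Big)Q_a\Big)[f]\,dt .
\]
Integrate the first term by parts in $t$. The result is
\[
\frac{\partial G_af}{\partial\bar z_j}=\frac1{k!}\int_0^\infty\chi\,t^{k}B_j[f]\,dt-\frac1{k!}\int_0^\infty\chi'\,t^k\,\frac{\partial Q_a}{\partial\bar z_j}[f]\,dt .
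\]
The last integral has bounded derivatives up to order $k$. By Lemmas \ref{L:B} and \ref{L:Cauchy}, a derivative of order $i\le m$ of $t^kB_j[f]$ is at most $C(t+\delta)^{k/2-1-i}\|f\|_\infty$. This is bounded, because $k/2-1=m$.

(2) Here $Q_1[f]=(-d/dt)^kf(z-t\nu)$. After $k$ integrations by parts,
\[
G_1f(z)=f(z)+\frac1{(k-1)!}\int_0^\infty(\chi\,t^{k-1})^{(k)}f(z-t\nu)\,dt,
\]
and $(\chi\,t^{k-1})^{(k)}$ is supported in $[t_0/2,t_0]$.

(3) Write $Q_a=a(z,\theta(z))Q_1+Q'$. The first summand is handled by (2). The polynomial $Q'$ is $1$-flat. By Lemma \ref{L:Cauchy}, its contribution to $G_af$ and the gradient of that contribution are bounded by $C\|f\|_\infty$ times
\[
\int_0^{t_0}(t+\delta)^{-1/2}\,dt\le C\qquad\text{and}\qquad\int_0^{t_0}(t+\delta)^{-3/2}\,dt\le C\delta^{-1/2},
\]
respectively.
\end{proof}

\section{The $\dbar$-equation along $\Sigma$ in dimension two}\label{S:two}

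In this section $n=2$. Put
\[
\ell=(\rho_{z_2},-\rho_{z_1}),\qquad L=\ell\cdot\partial,\qquad Z=\nu\cdot\partial,\qquad \lambda=\sum\rho_{z_j\bar z_k}\ell_j\bar\ell_k .
\]
Then $L\rho=0$ and $Z\rho=1$, and $\lambda\ge0$ on $M$. Differentiating $\theta\cdot\ell=0$ gives
\begin{equation}\label{E:Lell}
\bar L\ell=-\lambda\nu+q\ell
\end{equation}
for a smooth function $q$. Hence $[L,\bar L]=\lambda T-qL+\bar q\bar L$, where $T=Z-\bar Z$ is tangent to $M$.

Below, $\|\cdot\|_s$ is the norm of $W^s(M)$ and $\|\cdot\|=\|\cdot\|_0$. Functions may take values in $\C^d$, and $D=\bar L+E$, where $E$ is an arbitrary smooth $d\times d$ matrix function on $M$.

\subsection{Two estimates on the boundary}

The first estimate uses Kohn's weights $e^{\mu|z|^2}$; compare \cite{Koh73,Koh86}.

\begin{lemma}\label{L:weight}
For $s\in\R$ and smooth $v$,
\[
\|v\|_s\le C\big(\|Dv\|_s+\|\lambda v\|_{s+1}+\|v\|_{s-1}\big).
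\]
\end{lemma}

\begin{proof}
Let $\varphi=|z|^2$ and $\mu\ge1$. In this proof $C$ is independent of $\mu$, while $C_\mu$ may depend on it.

Put $P=\bar L-\mu\bar L\varphi$. Its adjoint on $M$ is $P^*=-L-\mu L\varphi+c$, with $c$ smooth and independent of $\mu$. By \eqref{E:Lell},
\[
\bar LL\varphi=|\ell|^2-\lambda Z\varphi+qL\varphi,
\]
and $L\bar L\varphi$ is the conjugate of this. Therefore
\begin{align*}
[P^*,P]&=-[L,\bar L]+\mu(L\bar L+\bar LL)\varphi-\bar Lc\\
&=2\mu|\ell|^2-\lambda T-\mu\lambda(Z+\bar Z)\varphi-qP^*-\bar qP+(qc-\bar Lc).
\end{align*}
Insert this in the identity $\|Pw\|^2=\|P^*w\|^2+([P^*,P]w,w)$, and use $\|P^*w\|^2$ to absorb the term containing $qP^*$. Since $|\ell|$ is bounded below, for large $\mu$
\[
\mu\|w\|^2\le C\big(\|Pw\|^2+\|\lambda Tw\|^2\big)+C_\mu\|\lambda w\|^2 .
\]
With $w=e^{\mu\varphi}u$, this becomes
\begin{equation}\label{E:Carleman}
\mu\|e^{\mu\varphi}u\|^2\le C\big(\|e^{\mu\varphi}\bar Lu\|^2+\|e^{\mu\varphi}\lambda Tu\|^2\big)+C_\mu\|\lambda u\|^2 .
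\end{equation}

Let $\Lambda$ be an invertible, scalar, elliptic pseudodifferential operator of order $s$ on $M$, and take $u=\Lambda v$. Then
\[
\bar Lu=\Lambda Dv+A_1u,\qquad \lambda Tu=\Lambda T(\lambda v)+A_2u,
\]
where $A_1,A_2$ have order $0$ and do not depend on $\mu$. Since $[e^{\mu\varphi},A_i]$ has order $-1$,
\[
\|e^{\mu\varphi}A_iu\|\le C\|e^{\mu\varphi}u\|+C_\mu\|v\|_{s-1}.
\]
Also $\|\lambda u\|\le C(\|\lambda v\|_s+\|v\|_{s-1})$. Now fix $\mu$ so large that the terms $C\|e^{\mu\varphi}u\|^2$ are absorbed by the left side of \eqref{E:Carleman}.
\end{proof}

The second estimate replaces $\lambda$ by any power of it. Pseudoconvexity is used here.

\begin{lemma}\label{L:power}
For $s\in\R$, an integer $K\ge1$, and smooth $v$,
\[
\|\lambda v\|_{s+1}\le C\big(\|\lambda^Kv\|_{s+2K}+\|v\|_{s-1/2}\big).
\]
\end{lemma}

\begin{proof}
By a partition of unity, assume that $v$ is supported in a coordinate patch and that $0\le\lambda\in C^\infty_c(\R^3)$. Let $y$ be the variable dual to $x\in\R^3$, put $\langle y\rangle=(1+|y|^2)^{1/2}$, and set $\tau=\lambda(x)\langle y\rangle^{3/2}$. Choose $\kappa\in C_c^\infty(\R)$ equal to $1$ near $0$. Then $\lambda=m_0+\lambda^Km_1$, where
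\[
m_0=\langle y\rangle^{-3/2}\,\tau\kappa(\tau),\qquad m_1=\langle y\rangle^{3(K-1)/2}\,\tau^{1-K}(1-\kappa(\tau)).
\]
Because $\lambda\ge0$, Glaeser's inequality $|\nabla\lambda|^2\le C\lambda$ holds. It implies
\[
|\partial_x^\alpha\partial_y^\beta\tau|\le C_{\alpha\beta}\,(1+\tau)\,\langle y\rangle^{3|\alpha|/4-|\beta|}.
\]
Indeed, Glaeser's inequality handles $|\alpha|=1$, and the other cases are immediate. By the chain rule, $m_0\in S^{-3/2}_{1,3/4}$ and $m_1\in S^{3(K-1)/2}_{1,3/4}$.

An operator with symbol in $S^r_{1,3/4}$ maps $W^{s+r}$ to $W^s$ for all $s$, and so does its transpose \cite[Chap.~II]{Tay81}. Transposing the identity $\lambda=\operatorname{Op}(m_0)+\lambda^K\operatorname{Op}(m_1)$ gives
\[
\lambda v=\operatorname{Op}(m_0)^tv+\operatorname{Op}(m_1)^t(\lambda^Kv).
\]
The estimate follows, since $1+3(K-1)/2\le2K$.
\end{proof}

\subsection{Solvability modulo the Levi form}

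\begin{proposition}\label{P:boundary}
Let $s\in\R$ and $K\ge1$. Every $g\in W^s(M,\C^d)$ can be written
\[
g=(\bar L+E)b+\lambda^Kc,\qquad b\in W^s,\quad c\in W^{s-2K}.
\]
\end{proposition}

\begin{proof}
The transpose of $\bar L+E$ is $-D'$, where $D'=\bar L+E'$ is an operator of the same kind. Put $r=-s$. Lemmas \ref{L:weight} and \ref{L:power} give, for smooth $v$,
\begin{equation}\label{E:apriori}
\|v\|_r\le C\big(\|D'v\|_r+\|\lambda^Kv\|_{r+2K}+\|v\|_{r-1/2}\big).
\end{equation}
By the Hahn-Banach theorem, it suffices to prove this without the last term.

Let $\mathcal N$ be the space of limits in $W^r$ of smooth $v_j$ such that $\|D'v_j\|_r\to0$ and $\|\lambda^Kv_j\|_{r+2K}\to0$. If the last term of \eqref{E:apriori} cannot be dropped, then Rellich's lemma and \eqref{E:apriori} produce a nonzero element of $\mathcal N$. Moreover $\|v\|_r\le C\|v\|_{r-1/2}$ on $\mathcal N$, so $\mathcal N$ is finite-dimensional.

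Since $\bar Lz_1=\bar Lz_2=0$, multiplication by $z_1$ and by $z_2$ preserves $\mathcal N$. These commuting maps have a common eigenvector $v\neq0$, and $v$ is then supported at a single point. Thus $v$ is a finite combination of derivatives of a point mass. The top order part of $D'v$ is obtained from that of $v$ by multiplication with the symbol of $\bar L$, which is a nonzero linear form. Hence $D'v\ne0$, contradicting $v\in\mathcal N$.
\end{proof}

\subsection{Passage to $\Sigma$}

The frame in \eqref{E:eta} can now be chosen globally: $\eta=(\xi\cdot\ell)/(\xi\cdot\nu)$. Functions on $X$ will be sought as polynomials in $\eta$ with coefficients depending on $z\in U$. Such functions are holomorphic in $\xi$, so on them $\dbar$ is the $\dbar$ in $z$ at fixed $\xi$.

Let $\bar{\mathcal L}$ and $\bar{\mathcal Z}$ denote $\bar L$ and $\bar Z$ acting at fixed $\xi$. Expanding the derivatives of $\ell$ and $\nu$ in the basis $\ell,\nu$ and using \eqref{E:Lell} gives
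\begin{equation}\label{E:lifted}
\begin{split}
\bar{\mathcal L}&=\bar L+(-\lambda+\beta_1\eta+\beta_2\eta^2)\,\partial_\eta,\\
\bar{\mathcal Z}&=\bar Z+(\gamma_0+\gamma_1\eta+\gamma_2\eta^2)\,\partial_\eta .
\end{split}
\end{equation}
The $\beta_i,\gamma_i$ are smooth, and on the right sides $\bar L,\bar Z$ act on the coefficients.

\begin{proposition}\label{P:lift}
Let $\omega$ be a smooth $\dbar$-closed $(0,1)$-form near $M$, and let $N\ge1$. There is a polynomial $b$ in $\eta$, with $C^{N+1}$ coefficients, such that $\omega-\dbar b$ is $N$-flat.
\end{proposition}

\begin{proof}
Proposition \ref{P:boundary} is applied once, with $s$ as large as desired. The later steps lose a number of derivatives that depends only on $N$. All coefficients can therefore be assumed to have any prescribed finite smoothness. Ideals are taken among polynomials in $\eta$ with such coefficients.

\smallskip
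\emph{Step 1: the equation on $M$.} Identify polynomials of degree less than $2N$ with $\C^{2N}$-valued functions. On them, $\bar{\mathcal L}$ followed by reduction modulo $\eta^{2N}$ has the form $\bar L+E$. Proposition \ref{P:boundary}, with $K=4N$, gives $b$ such that on $M$
\[
\omega(\bar L)-\bar{\mathcal L}b\in(\lambda^{4N},\ \eta^{2N}).
\]
Suppose that the error is $\lambda^jF$ modulo $\eta^{2N}$, where $j\ge2$ and $F\in(\eta^i)$. Let $\tilde F=\int_0^\eta F\,d\eta\in(\eta^{i+1})$. By \eqref{E:lifted},
\[
\bar{\mathcal L}\big(-\lambda^{j-1}\tilde F\big)=\lambda^jF-\lambda^{j-1}(\beta_1\eta+\beta_2\eta^2)F-\bar L\big(\lambda^{j-1}\tilde F\big).
\]
Replacing $b$ by $b-\lambda^{j-1}\tilde F$ therefore leaves an error in $(\lambda^{j-2}\eta^{i+1},\eta^{2N})$. After $2N$ such corrections, $\omega(\bar L)-\bar{\mathcal L}b\in(\eta^{2N})$ on $M$. Extend the coefficients of $b$ to $U$.

\smallskip
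\emph{Step 2: the normal direction.} Let $e=\omega-\dbar b$, with components $e_L=e(\bar L)$ and $e_Z=e(\bar Z)$. It will be arranged, by induction on $j=0,\dots,N$, that
\begin{equation}\label{E:induction}
e_Z\in(\rho^j,\ \eta^{2N-j}),\qquad e_L\in(\rho^{j+1},\ \eta^{2N-j}).
\end{equation}
The case $j=0$ is Step 1. Given \eqref{E:induction}, write $e_Z\equiv\rho^jh$ modulo $\eta^{2N-j}$, and add $\rho^{j+1}h/(j+1)$ to $b$. Since $\bar L\rho=0$ and $\bar Z\rho=1$, both new components lie in $(\rho^{j+1},\eta^{2N-j})$. Write $e_L\equiv\rho^{j+1}h'$ modulo $\eta^{2N-j}$.

For fixed $\xi$ the form $e$ is $\dbar$-closed, so $\bar{\mathcal Z}e_L-\bar{\mathcal L}e_Z$ is a combination of $e_L$ and $e_Z$ with smooth coefficients. By \eqref{E:lifted}, this gives
\[
(j+1)\rho^jh'\in(\rho^{j+1},\ \eta^{2N-j-1}).
\]
Thus the coefficients of $\eta^i$ in $h'$ vanish on $M$ for $i<2N-j-1$. Hence $e_L\in(\rho^{j+2},\eta^{2N-j-1})$, and \eqref{E:induction} holds for $j+1$.

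When $j=N$, both components lie in $(\rho^N,\eta^N)$, so $e$ is $N$-flat.
\end{proof}

\begin{corollary}\label{C:two}
If $n=2$, Gleason systems of every order exist at every $p\in\Omega$.
\end{corollary}

\begin{proof}
Take $p=0$, and put
\[
\phi_j=\frac{\bar z_j}{|z|^2},\qquad \omega=\frac{\bar z_2\,d\bar z_1-\bar z_1\,d\bar z_2}{|z|^4}.
\]
Away from $0$, one has $\dbar\phi_1=z_2\omega$, $\dbar\phi_2=-z_1\omega$ and $\dbar\omega=0$. With $b$ from Proposition \ref{P:lift}, set $a_1=\phi_1-z_2b$ and $a_2=\phi_2+z_1b$. Then $z_1a_1+z_2a_2=1$, and each $\dbar a_j$ is a multiple of $\omega-\dbar b$ by a smooth function.
\end{proof}

\section{Domains of finite ideal type}\label{S:ideal}

Now $n\ge2$ is arbitrary. Kohn's ideals will be used to construct almost holomorphic partitions of unity along $\Sigma$.

\subsection{Kohn's ideals}

Let $x\in M$. The real radical of an ideal of smooth germs at $x$ consists of the germs $g$ such that $|g|^r\le|h|$ near $x$, for some integer $r\ge1$ and some $h$ in the ideal. Set $I_0=\{0\}$. Let $I_{k+1}$ be the real radical of the ideal generated by $I_k$, by $\rho$, and by the coefficients of the forms
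\begin{equation}\label{E:Kohn}
\partial f_1\wedge\dots\wedge\partial f_j\wedge\partial\rho\wedge\dbar\rho\wedge(\partial\dbar\rho)^{n-1-j},\qquad f_i\in I_k,\quad 0\le j\le n-1 .
\end{equation}
In \eqref{E:Kohn} and in the next proof, $\partial$ is the usual operator on forms. The domain has \emph{finite ideal type} if for each $x\in M$ some $I_k$ contains $1$. By the theorems of Kohn \cite{Koh79} and Diederich and Forn{\ae}ss \cite{DF78}, every bounded pseudoconvex domain with real-analytic boundary has finite ideal type.

Let $\tilde x\in\Sigma$ be the point over $x$, and assume $\rho_{z_n}(x)\ne0$. Use holomorphic coordinates $(z,w)$ on $X$ with $\xi=(w,1)$. Put $y_l=\rho_{z_l}/\rho_{z_n}$ for $l<n$, and $d=2n-1$. Near $\tilde x$, the set $\Sigma$ is the zero set of
\[
V_0=\rho^2+|w-y(z)|^2 .
\]

\begin{definition}\label{D:chain}
A chain at $\tilde x$ is a finite sequence of germs $V_0,V_1,\dots,V_r$ with $V_{i+1}=V_i+|h_i|^2$, where $h_i$ is the coefficient of $\dbar g_1\wedge\dots\wedge\dbar g_d$. Here $g_1,\dots,g_d$ are smooth germs, depending on $i$, that satisfy $|g_l|\le CV_i^\ve$ for some $C,\ve>0$.
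\end{definition}

\begin{lemma}\label{L:chain}
If $\Omega$ has finite ideal type, there is a chain with $V_r(\tilde x)>0$.
\end{lemma}

\begin{proof}
Let $J$ be the set of smooth germs $g$ at $\tilde x$ with $|g|\le CV_r^\ve$ for some chain and some $C,\ve>0$. Two chains can be concatenated, since the condition on the $g_l$ persists when $V_i$ is increased. Hence $J$ is an ideal. It equals its real radical, is closed under conjugation, and contains $\rho$ and $w_l-y_l$. It also contains the coefficient of $\dbar g_1\wedge\dots\wedge\dbar g_d$ whenever all $g_l\in J$.

It suffices to show that $I_k\subset J$ for all $k$. Assume this for $k$. Since $\partial\rho=\rho_{z_n}(dz_n+\sum y_l\,dz_l)$,
\[
\dbar\partial\rho\equiv\rho_{z_n}\sum_l\dbar y_l\wedge dz_l
\]
modulo forms divisible by $\partial\rho$. So the conjugate of a coefficient of \eqref{E:Kohn} is a combination, with smooth coefficients, of the coefficients of the $(0,n)$-forms
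\[
\dbar\bar f_1\wedge\dots\wedge\dbar\bar f_j\wedge\dbar\rho\wedge\dbar y_{l_1}\wedge\dots\wedge\dbar y_{l_{n-1-j}} .
\]
Write $\dbar y_l=-\dbar(w_l-y_l)$, and take the wedge product with the $n-1$ forms $\dbar(\bar w_l-\bar y_l)=d\bar w_l-\dbar\bar y_l$. The coefficient is unchanged up to sign, and is now seen to lie in $J$. Thus $I_{k+1}\subset J$.
\end{proof}

\subsection{Almost holomorphic cutoff functions}

Fix a chain as in Lemma \ref{L:chain}. Let $O$ be a neighborhood of $\tilde x$ so small that the inequalities in Definition \ref{D:chain} hold on $\overline O$ and $V_r>0$ there. Say that $u\in C_c^{N+1}(O)$ has \emph{property $(V,N)$} if all derivatives of $\dbar u$ of order at most $N$ are $O(V^N)$.

The correction used below is the almost holomorphic extension of H\"ormander and Wermer \cite{HW68}, cut off where it degenerates.

\begin{lemma}\label{L:descent}
For each $N$ there is $K$ such that the following holds for $0\le i<r$. If $u$ has property $(V_{i+1},K)$, then there is $u'$ with property $(V_i,N)$ and $\supp(u'-u)\subset\supp\dbar u$.
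\end{lemma}

\begin{proof}
Write $V=V_i$ and $h=h_i$, and let $g=(g_1,\dots,g_d)$ and $\ve$ be as in Definition \ref{D:chain}. On $\{h\ne0\}$ let $Y_1,\dots,Y_d$ be the $(0,1)$ vector fields with $Y_lg_j=\delta_{lj}$. Their coefficients are smooth functions divided by $h$. They commute, since each $[Y_l,Y_j]$ is a $(0,1)$ field that annihilates $g$.

Choose an integer $A$ with $\ve(A-N)\ge N$, and set
\[
F=\sum_{1\le|\alpha|\le A}\frac{(-g)^\alpha}{\alpha!}\,Y^\alpha u .
\]
Cancellation of consecutive terms gives
\begin{equation}\label{E:telescope}
Y_l(u+F)=\sum_{|\alpha|=A}\frac{(-g)^\alpha}{\alpha!}\,Y_lY^\alpha u .
\end{equation}
Let $\kappa\in C^\infty(\R)$ equal $1$ on $(-\infty,1]$ and $0$ on $[2,\infty)$. Define $u'=u+\kappa(V/|h|^2)F$ where $h\ne0$, and $u'=u$ where $h=0$. The support condition holds, because $F$ involves $u$ only through $\dbar u$.

Where $V\le2|h|^2$, the derivatives of $\dbar u$ of order at most $K$ are $O(|h|^{2K})$. The fields $Y_l$ and the cutoff introduce a negative power of $|h|$ that is bounded in terms of $A$ and $N$. So for large $K$, all derivatives of $u'-u$ of order at most $N+1$ are $O(|h|^{2N+2})$ on $\{h\neq0\}$. In particular $u'\in C^{N+1}$.

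Where $V\ge|h|^2$, one has $V_{i+1}\le2V$, and the required bound holds separately for $\dbar u$ and $\dbar(u'-u)$. Where $V<|h|^2$, the cutoff equals $1$ and \eqref{E:telescope} applies. After at most $N$ differentiations, each term still contains $A-N$ factors $g_l$, and the other factors are bounded if $K$ is large. The result is $O(V^{\ve(A-N)})=O(V^N)$.
\end{proof}

\begin{corollary}\label{C:ideal}
If $\Omega$ has finite ideal type, Gleason systems of every order exist at every $p\in\Omega$.
\end{corollary}

\begin{proof}
Let $\tilde x\in\Sigma$, and shrink $O$ so that one of the functions $z_j-p_j$ has no zero on $\overline O$. Any $u\in C_c^\infty(O)$ that equals $1$ near $\tilde x$ has property $(V_r,K)$ for all $K$. Applying Lemma \ref{L:descent} $r$ times gives a function in $C_c^{N+1}(O)$ that equals $1$ near $\tilde x$ and whose $\dbar$ is $N$-flat.

Choose finitely many such functions $u_i$ so that the interiors of the sets $\{u_i=1\}$ cover $\Sigma$. Put $v_i=u_i\prod_{l<i}(1-u_l)$. Then $\sum v_i=1$ near $\Sigma$, and each $\dbar v_i$ is $N$-flat. For each $i$ choose $j(i)$ such that $z_{j(i)}\neq p_{j(i)}$ on $\supp v_i$. The functions
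\[
a_j=\sum_{i:\,j(i)=j}\frac{v_i}{z_j-p_j}
\]
form a Gleason system of order $N$.
\end{proof}

\section{Gleason's problem}\label{S:Gleason}

\subsection{Removing a smooth error}

The following theorem of Kohn \cite{Koh73} will be used; see also \cite[Chap.~6]{CS01}. On a smoothly bounded pseudoconvex domain, for integers $m\ge0$ and $q\ge1$, there is a bounded linear solution operator for $\dbar$ from the $\dbar$-closed $(0,q)$-forms in $W^m$ to the $(0,q-1)$-forms in $W^m$.

Fix a closed ball $B_0\subset\Omega$ centered at $p$. Choose $\phi=(\phi_1,\dots,\phi_n)$ smooth on $\C^n$ with $\phi_j=(\bar z_j-\bar p_j)/|z-p|^2$ outside $B_0$. Let $\mathcal E^{r,q}$ be the space of $(0,q)$-forms on $\Omega$ with values in $\bigwedge^r\C^n$ and coefficients in $W^m(\Omega)$. Let $\iota$ denote contraction with $z-p$. Both $\iota$ and $\phi\wedge{}$ act only on the factor $\bigwedge^r\C^n$, so $\iota$ commutes with $\dbar$. The next lemma is the standard Koszul complex argument \cite{Hor67}.

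\begin{lemma}\label{L:Koszul}
Let $r,q\ge1$. Suppose that $\alpha\in\mathcal E^{r,q}$ vanishes on $B_0$, and that $\dbar\alpha=0$ and $\iota\alpha=0$. Then there is $u\in\mathcal E^{r,q-1}$, depending linearly and boundedly on $\alpha$, with $\dbar u=\alpha$ and $\iota u=0$.
\end{lemma}

\begin{proof}
Use downward induction on $q$; the case $q>n$ is trivial. Put $\beta=\phi\wedge\alpha$, so that $\iota\beta=\alpha$. The form $\dbar\beta$ involves no derivatives of $\alpha$. It lies in $\mathcal E^{r+1,q+1}$ and satisfies the hypotheses of the lemma. Hence $\dbar\beta=\dbar v$ for some $v\in\mathcal E^{r+1,q}$ with $\iota v=0$. Solve $\dbar w=\beta-v$ by Kohn's theorem, and set $u=\iota w$.
\end{proof}

\subsection{The solution operator}

By Corollaries \ref{C:two} and \ref{C:ideal}, the theorem stated in the Introduction follows from the next one.

\begin{theorem}\label{T:main}
Let $\Omega\subset\C^n$ be bounded and pseudoconvex with $C^\infty$ boundary. Suppose there is a Gleason system of order $4n+12$ at $p\in\Omega$. Then there are $\psi_j\in C^1(\overline\Omega)$ and bounded linear operators $K_j:H^\infty(\Omega)\to C^{1/2}(\overline\Omega)$ such that the functions $g_j=\psi_jf+K_jf$ are holomorphic and
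\[
f-f(p)=\sum(z_j-p_j)g_j\qquad\text{for all } f\in H^\infty(\Omega).
\]
\end{theorem}

\begin{proof}
It suffices to treat functions with $f(p)=0$, since the term $\psi_jf(p)$ can be included in $K_jf$. Take $m=n+2$ and $k=2m+2$, so that $2k=4n+12$. Let $a_1,\dots,a_n$ be the given system. By linearity and Proposition \ref{P:G}(2),
\[
\sum(z_j-p_j)\,G_{a_j}f=G_1f=f+Sf\qquad\text{on } U\cap\Omega .
\]
On a ball $B_1\subset\subset\Omega$ concentric with $B_0$ and slightly larger, $f=\sum(z_j-p_j)h_j$ with
\[
h_j(z)=\int_0^1\frac{\partial f}{\partial z_j}\big(p+t(z-p)\big)\,dt .
\]
Choose $\kappa\in C_c^\infty(U)$ equal to $1$ near $M$, and $\kappa_0\in C_c^\infty(B_1)$ equal to $1$ on $B_0$. Assume $U\cap B_1=\emptyset$. Define
\[
\gamma_j=\kappa\,G_{a_j}f+\kappa_0h_j+\phi_j\big((1-\kappa-\kappa_0)f-\kappa\,Sf\big).
\]
The last factor vanishes on $B_0$, so $\sum(z_j-p_j)\gamma_j=f$ on $\Omega$. The forms $\dbar\gamma_j$ vanish on $B_0$. By Proposition \ref{P:G}(1) and (2), together with interior Cauchy estimates, their derivatives of order at most $m$ are bounded by $C\|f\|_\infty$.

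Lemma \ref{L:Koszul} now applies to $\alpha=(\dbar\gamma_1,\dots,\dbar\gamma_n)$. It gives $u_j$, linear in $f$, with
\[
\dbar u_j=\dbar\gamma_j,\qquad \sum(z_j-p_j)u_j=0,\qquad \|u_j\|_{W^{n+2}(\Omega)}\le C\|f\|_\infty .
\]
Thus $g_j=\gamma_j-u_j$ is holomorphic and $\sum(z_j-p_j)g_j=f$.

Put $\psi_j(z)=\kappa(z)\,a_j(z,\theta(z))$ and $K_jf=g_j-\psi_jf$. Proposition \ref{P:G}(3) and the embedding $W^{n+2}(\Omega)\subset C^1(\overline\Omega)$ give
\[
|K_jf|\le C\|f\|_\infty,\qquad |\nabla K_jf|\le C\operatorname{dist}(z,M)^{-1/2}\|f\|_\infty .
\]
By the Hardy-Littlewood lemma, $\|K_jf\|_{C^{1/2}(\overline\Omega)}\le C\|f\|_\infty$.
\end{proof}

\begin{corollary}\label{C:algebra}
Let $\Omega$ be a smoothly bounded pseudoconvex domain in $\C^2$, or a bounded pseudoconvex domain with real-analytic boundary in $\C^n$. Let $\mathcal A$ be $A(\Omega)$ or $H^\infty(\Omega)$, and let $p\in\Omega$.
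\begin{enumerate}
\item The ideal $\{f\in\mathcal A:f(p)=0\}$ is generated by $z_1-p_1,\dots,z_n-p_n$.
\item Evaluation at $p$ is the only character of $\mathcal A$ that sends each $z_j$ to $p_j$.
\end{enumerate}
\end{corollary}

\begin{proof}
If $f\in\mathcal A$, then $\psi_jf+K_jf\in\mathcal A$, which proves (1). For (2), apply the character to $f-f(p)=\sum(z_j-p_j)g_j$.
\end{proof}

\subsection{An example}

Suppose that $p$ lies on no complex tangent hyperplane of $M$. This holds, for instance, when $\Omega$ is convex. Then $\theta(z)\cdot(z-p)\ne0$ on $M$, and the functions
\[
a_j(z,\xi)=\frac{\xi_j}{\xi\cdot(z-p)}
\]
are holomorphic near $\Sigma$. They form a Gleason system of every order, so Theorem \ref{T:main} applies in all dimensions. Formally, $a_j$ is the symbol of Leibenzon's operator: differentiate in $z_j$, then invert the radial derivative. Sections \ref{S:two} and \ref{S:ideal} supply a substitute for this symbol when its denominator vanishes on $\Sigma$.

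\begin{remark}\label{R:open}
For $n\ge3$ and infinite ideal type, it is not determined here whether Gleason systems always exist. In dimension two, Step 1 of Proposition \ref{P:lift} is a single equation with no compatibility conditions, so an a priori estimate for its transpose suffices. In higher dimensions the corresponding system is overdetermined, and the proof of Proposition \ref{P:boundary} does not apply.
\end{remark}

\end{document}
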